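\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\cx{{\mathbb C}}
\def\PP{{\mathbb P}}\def\A{{\mathbb A}}\def\Gm{{\mathbb G}_m}
\def\O{{\mathcal O}}\def\H{{\mathcal H}}\def\C{{\mathcal C}}
\def\N{{\mathcal N}}\def\E{{\mathcal E}}\def\T{{\mathcal T}}
\def\F{{\mathcal F}}\def\g{{\mathfrak g}}\def\bP{{\mathbf P}}
\def\cc{{\mathsf c}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\NS}{NS}

\begin{document}

\title{\bf Section Class DT Invariants of Abelian Fibrations}
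\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We calculate the Donaldson-Thomas invariants of degree one over the base for threefolds fibered in abelian surfaces whose singular fibers are elliptic scrolls. The answer is a Borcherds product determined by Noether-Lefschetz numbers. For the Gross-Popescu Calabi-Yau threefold this proves the quasi-modularity conjecture of Hosono and Takagi for section classes in every genus.
\end{abstract}

\vspace{.6cm}

Let $\pi:X\to C$ be a flat morphism from a smooth complex projective threefold to a smooth curve, with a section $\sigma$. We call $X$ an {\em abelian fibration} if each fiber is an abelian surface or a scroll. A {\em scroll} is the normal crossing surface obtained from $\PP(\O\oplus L)$, where $L$ is a line bundle of degree zero on an elliptic curve, by gluing the two canonical sections by a translation. For a singular fiber $X_x$, let $R_x$ and $E_x$ be the classes of a ruling and of the double curve. Examples are the product $S\times E$ of a general elliptic $K3$ surface and an elliptic curve, Schoen's threefold, and the Calabi-Yau threefold $V_8$ of Gross and Popescu \cite{GP}, whose fibers are $(1,8)$-polarized.

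When $K_X=0$ and $H^1(\O_X)=0$ we say that $X$ is Calabi-Yau, and we set
$$
DT_i\,=\,\sum DT_{n,\gamma}\,(-p)^nQ^\gamma ,
$$
summed over $n\in\Z$ and the curve classes $\gamma\in H_2(X,\Q)$ of degree $i$ over $C$. A curve of degree one consists of a section together with curves in fibers. Accordingly,
\begin{equation}\label{DT}
DT_0\,=\,Z_0\qquad\mbox{and}\qquad DT_1\,=\,-p\,Z_1\sum_{{\rm sections}\ \sigma'}Q^{[\sigma']}
\end{equation}
where $Z_0$ and $Z_1$ are series in fiber classes. They are defined for all abelian fibrations in Section 2.

The series $Z_1$ is known for $S\times E$. There it is the reciprocal of the Igusa cusp form, by theorems of Oberdieck-Pixton \cite{OP1} and Oberdieck-Shen \cite{OS}. For Schoen's threefold, the genus zero invariants of section classes were found in \cite{HSS} and quasi-modularity in all genera was proved in \cite{OP2}. Partial results for other threefolds with non-simple fibers are in \cite{BO} and \cite{Le}. All of this work depends on an elliptic fibration of $X$. The very general fiber of $V_8$ is a simple abelian surface, so these methods do not apply to it. Hosono and Takagi \cite{HT} used mirror symmetry to predict the Gromov-Witten invariants of $V_8$ in genus $g\le2$, and conjectured that the generating series are quasi-modular in every genus.

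Our main theorem gives $Z_0$ and $Z_1$ for every abelian fibration. Let $\lambda=\pi_*\omega_{X/C}$. Let $NL_{\gamma,j}$ be the Noether-Lefschetz number that counts Hodge classes of square $2j$ in the fibers with image $\gamma$ in $X$ (see (\ref{NL}) below). Put
$$
\vartheta=(p^{1/2}-p^{-1/2})\prod_{n>0}\frac{(1-py^n)(1-p^{-1}y^n)}{(1-y^n)^2},\qquad
\phi=\vartheta^2,\qquad \psi=-\vartheta^2\,(p\partial_p)^2\log\vartheta,
$$
and write $\phi(j,m)$ and $\psi(j,m)$ for the coefficients of $y^jp^m$.

\begin{mthm}
For every abelian fibration, $Z_0=\prod_x\prod_{d>0}(1-Q^{dE_x})^{-1}$ and
$$
Z_1\,=\,(1-p)^{-\deg\lambda}\prod_{\gamma,j,m}\big(1-p^mQ^\gamma\big)^{NL_{\gamma,j}\,\phi(j,m)}\;
\prod_x\prod_{h,d,m}\big(1-p^mQ^{hR_x+dE_x}\big)^{-\psi(hd,m)}.
$$
Here $x$ runs over the singular fibers, $\gamma$ over the nonzero effective fiber classes, $m\in\Z$, and $j,h,d\ge0$ with $(h,d)\neq(0,0)$.
\end{mthm}

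A {\em polarization of type $(1,t)$} is a relatively ample rational divisor class $\omega$ whose restriction to a smooth fiber is integral and primitive of square $2t$. It gives a specialization $Q^\gamma=q^{\omega\cdot\gamma}$. For Calabi-Yau $X$, let $GW_g$ be the generating series of connected genus $g$ GW invariants of degree one over $C$.

\begin{theorem}\label{mod}
Let $X$ be a Calabi-Yau abelian fibration with $s_X$ singular fibers and a polarization of type $(1,t)$.
\begin{itemize}
\item[(a)] Up to a monomial, $Z_1$ specializes to a meromorphic automorphic form of weight $2-s_X/2$ for the lattice $U\oplus\langle2t\rangle\oplus\langle-2\rangle$. If $t$ is not a square, this is a Hilbert modular form for $\Q(\sqrt t)$.
\item[(b)] $GW_0=\sum_{\sigma'}Q^{[\sigma']}\prod_x\prod_{h>0}(1-Q^{hR_x})^{-1}$, and for every $g$ the ratio $GW_g/GW_0$ specializes to a quasi-modular form of weight $4g$ for $\Gamma_0(t)$.
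\end{itemize}
\end{theorem}

\begin{cor}\label{V8}
For $V_8$ and every $g\geq0$, the series $GW_g$ is $64\prod_{n>0}(1-q^n)^{-8}$ times a quasi-modular form of weight $4g$ for $\Gamma_0(8)$. It is given explicitly by (\ref{GW}) and (\ref{N8}).
\end{cor}

This is the Hosono-Takagi conjecture for section classes. Their conjecture also concerns higher degrees over the base, and we prove nothing about those.

Our plan comes from Lee's calculation for elliptic multiple fibers \cite{L}. He uses the universality of the contribution of a special fiber to evaluate it on a convenient model, a free cyclic quotient of a product, and so reduces to the known answer for the product. Section 1 describes the corresponding models for scrolls, and Section 2 defines $Z_i$. In Section 3 we prove the universal property we need: each coefficient of $\log Z_i$ is the degree of a divisor class on a moduli space of fibers. In Section 4 we calculate this class away from the scrolls by localization. An induction on cyclic quotients then reduces the contribution of every scroll to $S\times E$. Section 5 deduces modularity. Noether-Lefschetz numbers have a similar role for {\em fiber} classes of $K3$ fibrations in \cite{MP} and \cite{PT}.

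\section{Local Model}

Write ${\bf e}(z)=e^{2\pi iz}$. Let $\Sigma$ be the toric surface with rays $(k,1)$, $k\in\Z$. It has torus coordinates $(z_1,\zeta)$, where $\zeta$ is a regular function whose zero fiber is an infinite chain of rational curves. Following Mumford, divide the region $|\zeta|\ll1$ of $\Sigma\times\cx^*$ by
$$
(z_1,z_2)\mapsto(\zeta z_1,{\bf e}(s)z_2)\qquad\mbox{and}\qquad (z_1,z_2)\mapsto({\bf e}(\ell)z_1,{\bf e}(\tau)z_2).
$$
This gives a family with parameters $(\zeta,\ell,s,\tau)$. For $\zeta={\bf e}(\rho)$ the fiber is the complex torus with lattice basis
$$
u_1=(1,0),\quad u_2=(\rho,s),\quad u_3=(0,1),\quad u_4=(\ell,\tau).
$$
For $\zeta=0$ it is the scroll with double curve $E=\cx/(\Z+\tau\Z)$, line bundle given by $\ell\in E$, and translation $s\in E$. The family is versal at a scroll. Indeed, $\partial_\zeta$ generates ${\mathcal E}xt^1(\Omega,\O)=\O_E$, and a locally trivial deformation is a deformation of $(E,\ell,s)$.

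The form $d\log z_1\wedge d\log z_2$ trivializes the relative dualizing sheaf, and every fiber has $h^1(\O)=2$ and $h^2(\O)=1$. The translations form the identity component $G$ of the relative automorphism group. Thus in any algebraic family of abelian surfaces and scrolls, $G$ is a smooth group scheme, and a section of the smooth locus identifies that locus with $G$. Its Lie algebra $\g$ satisfies $\det\g=\lambda^{-1}$.

Fix $t$, $c$ and $M$. Let $\H$ be the open subscheme of the pointed Hilbert scheme of $\PP^M$ that parametrizes abelian surfaces and scrolls with a marked smooth point and with $H^1(\O(1))=0$. We keep only the components on which $c_1(\O(1))=c\,\omega$ with $\omega$ of type $(1,t)$. Let $\partial\subset\H$ be the locus of scrolls and $\H^\circ$ its complement. The {\em type} of a polarized scroll is the pair $(\alpha,\beta)$ of $\omega$-degrees of its ruling and its double curve.

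\begin{lemma}\label{H}
\begin{itemize}
\item[(a)] If $H$ is ample on an abelian surface or a scroll, then the map $G\to\Pic$, $g\mapsto g^*H$, is unramified.
\item[(b)] $\H$ is smooth and $\partial$ is a smooth divisor.
\item[(c)] Each type satisfies $\alpha\beta=t$, and $\partial$ has at most one component of each type.
\end{itemize}
\end{lemma}

\begin{proof}
(a) This is standard for abelian surfaces. On a scroll the stabilizer of $H$ is a linear group. If it were infinite it would contain $\Gm\subset G$, and $H$ could be linearized. The weights of $H$ at the two fixed points of a ruling would then differ. This is impossible, since both points lie on the connected fixed curve $E$.

(b) Since $h^1(\O)$ is constant and $h^2(\O)=1$, the locus in the versal base over which $H=\O(1)$ extends has one equation. Its linear part sends the locally trivial deformation $\xi\otimes v\in H^1(\O)\otimes\g$ to $\xi\cup(v\lrcorner\, c_1(H))$. By (a) and Serre duality this is not always zero. So the locus is a smooth hypersurface transverse to $\zeta=0$, and $\H$ is smooth over it.

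(c) Put $u_{ab}=u_a\wedge u_b$. The monodromy around $\zeta=0$ is $u_2\mapsto u_2+u_1$. The invariant classes in $H_2$, their squares and their periods are
\begin{equation}\label{per}
\delta=hu_{12}+du_{34}+ku_{13}+k'u_{14},\qquad\delta^2=2hd,\qquad \per_\delta=hs-d\ell+k+k'\tau .
\end{equation}
Such a class specializes to $hR+dE$. The class $\omega$ is invariant with $(h,d)=(\beta,\alpha)$, so $\alpha\beta=t$. Let $r=\gcd(\alpha,\beta)$. Since $\omega$ is primitive and $\per_\omega=0$, the point $\epsilon=\frac\alpha r\ell-\frac\beta rs$ of $E$ has order exactly $r$.

The pairs $(E,\epsilon)$ form an irreducible family, and for each of them the pairs $(\ell,s)$ form a translate of an elliptic curve. The line bundles of given degrees on the scroll form a $\Gm$-bundle over a component of $\Pic E$. The choices of an embedding and of a smooth point are also irreducible. This proves (c).
\end{proof}

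For suitable $c$ and $M$, any finite set of abelian fibrations with polarizations of type $(1,t)$ comes from maps $f:C\to\H$. These maps are transverse to $\partial$ because the total spaces are smooth.

For $x\in C$, let $\Lambda_x$ be the group of classes in $H_2$ of a nearby smooth fiber that are invariant under the monodromy around $x$. By (\ref{per}), the period $\per_\delta$ of $\delta\in\Lambda_x$ is a holomorphic section of $\lambda^{-1}$ near $x$. Consider only classes $\delta$ of square $2j$ with image $\gamma$, and let $\mu$ be the number of these on a general fiber whose period vanishes identically. We define
\begin{equation}\label{NL}
NL_{\gamma,j}\,=\,-\mu\deg\lambda\,+\,\sum_{x\in C}\ \sum_{\delta\in\Lambda_x,\ \per_\delta\not\equiv0}{\rm ord}_x(\per_\delta).
\end{equation}
This definition does not involve a polarization. Given one, let $NL_{e,j}$ be the sum over all $\gamma$ with $\omega\cdot\gamma=e$.

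On $\H^\circ$, each $\per_\delta$ with $\delta\notin\Q\omega$ vanishes transversally. The sum of these zero sets over $\omega\cdot\delta=e$, $\delta^2=2j$ is an algebraic divisor, pulled back from Humbert surfaces. Let $\N_{e,j}\in\Pic\H$ be the class of its closure, minus $c_1(\lambda)$ if an integer multiple of $\omega$ has degree $e$ and square $2j$.

\begin{lemma}\label{closure}
$NL_{e,j}=\deg f^*\N_{e,j}$.
\end{lemma}

\begin{proof}
Adding a multiple of $\omega$ to $\delta$, we may assume $e,j>0$, so that the Hodge classes in question are effective. Take such classes $\delta$ on a sequence of smooth fibers that tends to a scroll. A subsequence of representing curves converges to a cycle on the scroll. That cycle lifts to the normalization, whose first homology is spanned by $u_3$ and $u_4$. Hence $\delta$ eventually has no $u_{23}$ or $u_{24}$ term. So it is of the form (\ref{per}) with $h,d$ bounded, and $\per_\delta=0$ bounds $k$ and $k'$.

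Near $\partial$ the closure is therefore a finite sum of divisors of the functions (\ref{per}), none of which vanishes on $\partial$ identically. A branch that contains $C$ has normal bundle $\lambda^{-1}$. The other branches give the second term of (\ref{NL}).
\end{proof}

We now describe the models on which the contributions of scrolls will be evaluated. For $N\geq2$, pull back the universal generalized elliptic curve over the stack ${\mathcal X}_1(N)$ to a smooth projective curve, by a nonconstant map that is unramified over the cusps. Such a map exists because the stack is a curve for $N\ge5$ and a weighted projective line for $N\le4$. The result is a smooth elliptic surface $S_N$ with a section of order $N$. Its singular fibers are of type $I_n$ with $n\,|\,N$, every such $n$ occurs, and the section generates each component group. Let $\Z_N$ act by this section on $S_N$ and by a translation of order $N$ on an elliptic curve $E$, and set
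$$
X_N\,=\,(S_N\times E)/\Z_N .
$$
When $S_N$ is a $K3$ surface, these threefolds appear in \cite{BO}. We also put $X_1=S\times E$, where $S$ is an elliptic $K3$ surface of Picard rank two with a section and $24$ nodal fibers.

If $N=\nu n$, a fiber $I_n$ gives a scroll in $X_N$ with normalization $(\PP^1\times E)/\Z_\nu$. This compactifies the model of a multiple fiber in \cite[Section 2]{L}. A smooth fiber $(F\times E)/\Z_N$ maps to $F/\Z_N$ and to $E/\Z_N$. The degrees over these two curves are given by divisor classes $\omega_1,\omega_2$ on $X_N$. They map $H_2$ of the fiber onto $\Z^2$, as one sees by wedging a lift of the generator of $\Z_N$ with suitable elements of $H_1(F)$ and $H_1(E)$. The ruling has degrees $(\nu,0)$ and the double curve $E/\Z_\nu$ has degrees $(0,n)$. Thus, for coprime $a,b>0$,
\begin{equation}\label{types}
a\omega_1+b\omega_2\ \mbox{ has type }(1,abN),\mbox{ and the scrolls have the types }(a\nu,bn)\mbox{ with }\nu n=N.
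\end{equation}

\section{The Invariants}

By a {\em family} we mean a smooth morphism $\C\to T$ of relative dimension one between smooth quasi-projective varieties, with a map $f:\C\to\H$ that is transverse to $\partial$ on each fiber. The curves need not be complete. Pulling back from $\H$ gives $\pi:X\to\C$ with a section $\sigma$ and a line bundle $H$, and $X$ is smooth over $T$.

Fix $i\in\{0,1\}$. Put $J=\O_X$ if $i=0$, and $J=I_\sigma$ if $i=1$. Let $P_{e,n}$ be the relative Quot scheme over $T$ of subsheaves $I\subset J$ such that $J/I$ is supported in finitely many fibers of $\pi$, has dimension at most one, $\omega$-degree $e$ and Euler characteristic $n$. We call $\pi({\rm supp}\,J/I)$ the {\em base locus}. For given $e$, the scheme is empty for $n\ll0$.

We need an obstruction theory that sees only a neighborhood of the base locus. The next lemma says that the section cannot acquire infinitesimal poles there.

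\begin{lemma}\label{pole}
Let $R$ be an affine $T$-scheme of finite type, $W\subset X_R$ a closed subscheme flat over $R$, and $U\subset\C_R$ an open set whose complement has finite fibers. Suppose that over $U$ the subscheme $W$ is a section $g\in G(U)$ that is the identity on $U_{\rm red}$. Then $g$ extends uniquely over $\C_R$.
\end{lemma}

\begin{proof}
Pull $H$ back by the action $G\times_\C X\to X$ and extend it to a coherent sheaf on $X\times_\C X$. This sheaf has finite Tor dimension over the smooth variety $T$. Let ${\mathcal K}$ be its derived pullback to $R$. Since $X_R$ is smooth over $R$, both $\O_W$ and $Rp_{2*}(p_1^*\O_W\otimes^L{\mathcal K})$ are perfect. The determinant of the latter is a section of $\Pic_{X/\C}$ over $\C_R$ that equals $g^*H$ over $U$.

The Picard scheme is separated because the fibers are integral. So this section lies in an infinitesimal neighborhood of the section $H$. By Lemma~\ref{H}(a), the corresponding neighborhood of the identity in $G$ is a closed subscheme of that neighborhood. Our section lies in this subscheme over the schematically dense set $U$, and hence everywhere.
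\end{proof}

\begin{lemma}\label{derived}
$P_{e,n}$ is the truncation of a derived scheme $\bP_{e,n}$ that is quasi-smooth of virtual dimension zero over $T$. It does not depend on $H$, and it has the following properties.
\begin{itemize}
\item[(a)] Its formation commutes with base change in $T$.
\item[(b)] Its relative tangent complex is $R\Gamma(\C,\T)$, where $\T$ is a complex supported on the base locus, with class $R\pi_*R{\mathcal H}om(J,J)-R\pi_*R{\mathcal H}om(I,I)$.
\item[(c)] An \'etale map $\C'\to\C$ over $T$ functorially induces an \'etale map $\bP'_{e,n}\to\bP_{e,n}$ on the open set where the base locus maps injectively.
\end{itemize}
\end{lemma}

\begin{proof}
We regard $I$ as a quasimap, as in \cite{N}. Let ${\mathfrak M}\to\C$ be the derived stack of rank one perfect complexes with trivialized determinant on the fibers of $\pi$. Along the section defined by $I$, its tangent complex is $\E=R\pi_*R{\mathcal H}om(I,I)_0[1]$ (cf. \cite{STV}). For $i=0$ put ${\mathfrak K}={\mathfrak M}$ and $\T=\E$. For $i=1$ put ${\mathfrak K}=[{\mathfrak M}/G]$ and $\T={\rm Cone}(\g\to\E)$. Ideal sheaves of smooth points form an open substack $G\subset{\mathfrak M}$. So in both cases $J$ defines an {\em open immersion} $\C\to{\mathfrak K}$, and $\T$ is supported on the base locus.

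Let $\bP_{e,n}$ be the formal completion of the derived stack of sections of ${\mathfrak K}$ along $P_{e,n}$. That is, an $R$-point is a section over $\C_R$ together with an identification of its restriction to $R_{\rm red}$ with a point of $P_{e,n}$. This functor inherits deformation theory from ${\mathfrak K}$. Its tangent complex $R\Gamma(\C,\T)$ is perfect because the base locus is finite over $R$. By \cite[Theorem C.0.9]{TV}, it is a derived scheme if its truncation is $P_{e,n}$.

To check this, let $R$ be classical and work locally on $\C_R$. For $i=1$, lift the trivialization of the $G$-torsor from $R_{\rm red}$. We then have an infinitesimal deformation of an ideal sheaf with fixed determinant. This is the ideal of a flat subscheme $W$ (cf. \cite[Lemma 6.13]{K}), which settles the case $i=0$. For $i=1$, Lemma~\ref{pole} shows that there is exactly one trivialization in which $W=\sigma$ off the base locus. The map $I_W\to\O_\sigma$ then vanishes on a schematically dense set, so $I_W\subset I_\sigma$. By uniqueness these local subsheaves glue to a point of $P_{e,n}$.

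Relative duality gives $\E^\vee\cong\E\otimes\lambda$. For $i=1$, the induced pairing on $\g$ agrees off the base locus with Mukai's form, which is a nonzero constant times the relative volume form. It therefore does so everywhere, and is nondegenerate. Thus
\begin{equation}\label{split}
\E\,=\,\g\oplus\T
\end{equation}
orthogonally. For both values of $i$ we get $\T^\vee\cong\T\otimes\lambda$. At a closed point, $\T$ is a torsion complex on a smooth curve. It has no negative cohomology because ${\mathcal H}om(I,I)=\O$. Duality exchanges its cohomology in degrees $a$ and $1-a$. So only degrees $0$ and $1$ occur, with equal lengths. This gives quasi-smoothness and the dimension.

Properties (a) and (b) are clear. For (c), glue a section on an \'etale neighborhood of the base locus to the section $J$ on the complement, by Nisnevich descent. The resulting map is an isomorphism on tangent complexes.
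\end{proof}

Applied to $\C\sqcup\C\to\C$, property (c) shows that superposition of quotients with disjoint base loci is \'etale, commutative and associative.

For an abelian fibration, $P_{e,n}$ is projective and splits according to the class $\gamma$ of $J/I$. We define
$$
Z_i\,=\,\sum_{\gamma,n}\deg[\bP_{\gamma,n}]^{vir}\,(-p)^nQ^\gamma .
$$

\begin{lemma}\label{CY}
The equations (\ref{DT}) hold when $X$ is Calabi-Yau. For $X_1=S\times E$, the series $-pZ_1$ records the Behrend-weighted Euler characteristics of ${\rm Hilb}(X_1)/E$ in degree one over $\PP^1$.
\end{lemma}

\begin{proof}
The case $i=0$ is the definition. The sections of $X$ form a smooth group scheme $\Gamma$ with Lie algebra $H^0(\g)$. Translation gives a bijective map from $\Gamma\times\coprod P_{\gamma,n}$ to the Hilbert scheme of curves of degree one. It is an isomorphism by Lemma~\ref{pole} applied to Artin schemes. If $K_X=0$, then (\ref{split}) makes the obstruction theory of $P_{\gamma,n}$ symmetric, so its virtual degree is the weighted Euler characteristic \cite{Be}. In the Calabi-Yau case, Lemma~\ref{H}(a) gives $\g\cong R^1\pi_*\O_X$, so $\Gamma$ is discrete. For $X_1$ we have $\Gamma=E$. In both cases $C=\PP^1$, and $\chi(\O_\sigma)=1$ accounts for the factor $-p$.
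\end{proof}

\section{Universal Property}

Fix $i$ and $(e,n)\ne(0,0)$. We will construct a $K$-theory class on $\C$ that represents a coefficient of $\log Z_i$. The idea that the logarithm of a factorizable system lives on the small diagonal is taken from \cite{Li} and \cite[Section 5.3]{Ok}. We need a form of it that commutes with base change. Two auxiliary integers enter the construction. Each argument involves finitely many families, and we take first $k$ and then $l$ large enough for all of them.

The sheaf $\pi_*(J/I\otimes H^k)$ is flat over $P_{e,n}$, of length $m=cke+n$. Its divisor defines a morphism
$$
{\sf b}:P_{e,n}\to\Sym^m_T\C ,
$$
and the support of this divisor is the base locus. The morphism is projective, because the equation of the divisor annihilates $J/I$.

Let $Y=\C^m_T$. A {\em cut} $\kappa$ is a partition of $\{1,\dots,m\}$ into two nonempty parts. Let $D_\kappa\subset Y$ be the sum of the diagonals $x_a=x_b$ with $a,b$ in different parts. The intersection of all the $D_\kappa$ is the small diagonal. For a set $K$ of cuts, put $D_K=\sum_{\kappa\in K}D_\kappa$.

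A {\em cube} $\F$ consists of a coherent sheaf $\F_K$ on $Y$ for each $K$, and isomorphisms $\F_K\to\F_{K\cup\kappa}$ over $Y\setminus D_\kappa$ for $\kappa\notin K$, such that all squares commute where they are defined. Cubes form an abelian category. For large $l$, the isomorphisms extend to maps
$$
\F_K(lD_K)\,\to\,\F_{K\cup\kappa}(lD_K+lD_\kappa).
$$
Two maps of coherent sheaves that agree off a divisor agree after multiplication by a power of its equation. So, after increasing $l$, the extensions are independent of choices, the squares commute on $Y$, and any given morphisms of cubes respect them. The total complex ${\rm Tot}(\F)$ is exact off each $D_\kappa$. Its cohomology is therefore supported on the small diagonal. The first projection gives a class $[\F]\in K(\C)$, which is additive in exact sequences of cubes.

Let $B_1,\dots,B_r$ be the blocks of the common refinement of the cuts in $K$, and put
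$$
\bP_K\,=\,\coprod\bP_{e_1,n_1}\times_T\dots\times_T\bP_{e_r,n_r}.
$$
The union is over $\sum(e_a,n_a)=(e,n)$ with $cke_a+n_a=|B_a|$. Let $\F^{a,b}_K$ be the pullback of $R^a{\sf b}_*h^{-b}(\O_{\bP_K})$ by the finite flat map $Y\to\prod\Sym_T^{|B_a|}\C$. Superposition makes each $\F^{a,b}$ a cube. We set
$$
\cc\,=\,\frac1{m!}\sum_{a,b}(-1)^{a+b}\,[\F^{a,b}]\ \in\ K(\C)_\Q .
$$

\begin{lemma}\label{cum}
\begin{itemize}
\item[(a)] The class $\cc$ commutes with \'etale maps $\C'\to\C$ and with every base change $T'\to T$ of smooth varieties.
\item[(b)] For an abelian fibration, $\chi(C,\cc)$ is the coefficient of $(-p)^nq^e$ in $\log Z_i$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Near the small diagonal the cubes pull back under \'etale maps, by Lemma~\ref{derived}(c). They also pull back under flat base change. It remains to treat a closed immersion $T'\subset T$. Resolve $\O_{T'}$ by vector bundles on $T$. Each of the three operations $h^{-b}(\O)$, $R^a{\sf b}_*$ and $h^*{\rm Tot}$ is compared with ${\rm Tor}_*(-,\O_{T'})$ by the usual spectral sequences. For the first two operations these are functorial for the \'etale maps that define the edges, so they are spectral sequences of cubes. For the third, the $E_2$ terms are supported on the small diagonal. Taking alternating sums gives the claim.

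(b) The pushforward of $\O(lD_K)$ to $\prod\Sym^{|B_a|}C$ is a vector bundle of rank $\prod|B_a|!$. By virtual Riemann-Roch \cite{FG} in dimension zero, the vertex $K$ therefore contributes $(-1)^{|K|}\prod|B_a|!\,\deg[\bP_K]^{vir}$ to $m!\,\chi(\cc)$. By the crosscut theorem for the lattice of set partitions, the sum of $(-1)^{|K|}$ over all $K$ with given blocks $B_1,\dots,B_r$ is $(-1)^{r-1}(r-1)!$. Hence
$$
\chi(\cc)\,=\,\sum_r\frac{(-1)^{r-1}}r\sum\ \prod_{a=1}^r\deg[\bP_{e_a,n_a}]^{vir},
$$
where the inner sum is over ordered decompositions of $(e,n)$ into nonzero terms.
\end{proof}

We would like to compare an arbitrary family with the {\em constant family} $\H\times\A^1\to\H$. The latter is not transverse to $\partial$. The following proof enlarges it so that transversality fails only in codimension two.

\begin{lemma}\label{univ}
Given finitely many abelian fibrations $f:C\to\H$, there are a class $\Theta\in\Pic(\H)_\Q$ and locally constant functions $\rho_0,\rho_1$ on $\H$ such that for each of them
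$$
{\rm rk}\,\cc=\rho_0\qquad\mbox{and}\qquad c_1(\cc)=f^*\Theta+\rho_1c_1(T_C).
$$
For the constant family $\H^\circ\times\A^1\to\H^\circ$, with $\Gm$ scaling $\A^1$ with tangent weight $z$, the rank of $\cc$ is $\rho_0$ and its equivariant first Chern class is $\Theta+\rho_1z$.
\end{lemma}

\begin{proof}
By Jouanolou's trick, we may replace $\H$ by an affine bundle over it that is an affine variety. This does not change $\Pic$. Splitting the map from the ideal of the diagonal to $\Omega_\H$ gives a map $\H\times\H\to T\H$ that is \'etale along the diagonal. Pull its \'etale locus back along a surjection $\H\times\A^r\to T\H$. We obtain an \'etale neighborhood $V$ of $\H\times0$ in $\H\times\A^r$ and a map ${\sf s}:V\to\H$. It satisfies ${\sf s}(y,0)=y$, and there its derivative along $\A^r$ is surjective.

A {\em germ} over a smooth variety $W$ consists of a smooth curve $\C\to W$ with a section $x$, a map $f:\C\to\H$, a line bundle $L$ on $W$, and a $W$-map $\xi:\C\to L$ that is zero and \'etale along $x$. We assume that $(fx)^{-1}\partial$ is nowhere dense, but we do not assume transversality. Over the vector bundle $W^+={\rm Hom}(L,\O^r)$, the formula
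$$
f^+(c,v)\,=\,{\sf s}\big(f(c),v(\xi(c))\big)
$$
defines a map to $\H$ from an \'etale neighborhood of the section $x$. It fails to be transverse at $x$ only if $fx\in\partial$ and $v$ satisfies a nontrivial affine equation. This is a locus of codimension at least two. So $x^*\cc$ has a well-defined rank and a first Chern class in $\Pic(W^+)_\Q=\Pic(W)_\Q$. By Lemma~\ref{cum}(a), these two invariants commute with pullback of germs. If $f$ is already transverse, restriction to $v=0$ shows that they are the invariants of the original family.

Given a germ, form the germ
$$
\{(c,u,w)\in\C\times_W(\A^1\times L)\ :\ \xi(c)=uw\}
$$
over $W\times\A^1$, with section $(x,u,0)$ and coordinate $w$. At $u=1$ it is the given germ. At $u=0$ it is the line bundle $L$ with the map $fx$, which is constant on fibers. Since $\Pic(W\times\A^1)=\Pic W$, these two germs have the same invariants. If $W$ is affine, the second is pulled back from the constant germ over $\H\times\PP^a$ with $L=\O(1)$, for large $a$. Define $\rho_0$ and $\Theta+\rho_1c_1(L)$ to be the invariants of this last germ. Over $\H^\circ$ it is the Borel construction of the constant family, which proves the final assertion.

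Now take an affine bundle $W\to C$ with $W$ affine, and let $x$ be its graph in $W\times C$. A relatively ample bundle can be twisted so as to be trivial on $x$. A high power then has a section without zeros on $x$, so $x$ has an affine neighborhood $\C$. On $\C$ the map $f$ lifts to the affine bundle chosen above, and there is a coordinate $\xi$ with $L=T_C$. Since $\Pic W=\Pic C$, the lemma follows.
\end{proof}

\section{Calculation}

We first calculate some Euler numbers. Let $S$ be a $K3$ or abelian surface and $\eta\subset S$ a set of $i$ points. Let ${\mathcal L}$ be a family of line bundles of square $2j$ on $S$, parametrized by a smooth projective variety $B$. On $B\times S^{[k]}$ put
$$
{\mathcal W}=\RHom_S(I_Z\otimes{\mathcal L}^{-1},I_\eta).
$$
If ${\rm Ext}^2$ vanishes, then ${\mathcal W}=[W_0\to W_1]$. The nonzero maps up to scale then form the zero scheme in $\PP(W_0)$ of a section of $W_1(1)$, as in \cite{GT}. Their cokernels have Euler characteristic $m=k-j-i$. If $T_B$ is trivial, the virtual Euler number of this zero scheme is
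\begin{equation}\label{res}
\Res_{x=0}\int_{B\times S^{[k]}}c(T_{S^{[k]}})\prod_a\frac{1+x+w_a}{x+w_a}\,dx
\end{equation}
where the $w_a$ are the Chern roots of ${\mathcal W}$. Let $\epsilon_i(j,m)$ denote (\ref{res}) when $S$ is abelian and $B$ is a component of $\Pic S$.

We will use two known evaluations in which $B$ is a point. Write $D=y\partial_y$ and $\Delta=y\prod(1-y^n)^{24}$.
\begin{itemize}
\item For a $K3$ surface and $j\ge-1$, the virtual Euler number is the coefficient of $y^jp^m$ in $\psi^i/(\phi\Delta)$ \cite[Theorem 1.2]{O}.
\item For the generator of an abelian surface of Picard rank one and $i=0$, the zero scheme is the relative Hilbert scheme of the linear system. It is smooth of the expected dimension, and its Euler number is the coefficient of $y^jp^m$ in $-D^2\log\vartheta$ \cite{GS}.
\end{itemize}

\begin{lemma}\label{euler}
$\epsilon_0(j,m)=0$ and $\epsilon_1(j,m)=\phi(j,m)$.
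\end{lemma}

\begin{proof}
Let ${\sf Z}$ be the sum over $k$ of $p^{k-j-i}$ times the integral in (\ref{res}), taken over $S^{[k]}$ only. Assume that ${\mathcal L}$ is trivial on $B\times\{pt\}$, or that $S$ is abelian and $i=0$. Put $\kappa_a=\int_Sc_1({\mathcal L})^a/a!\in H^*(B)$, so that $\kappa_2=j$. Apart from the factor $p^{-j-i}(1+1/x)^{\chi(\O_S)+j-i}$, the recursion of \cite{EGL} expresses each coefficient of ${\sf Z}$ as a universal polynomial in $\chi(\O_S)$, $i$ and the $\kappa_a$. Passing to disjoint copies of $S$ shows that only the linear terms contribute to the logarithm. Hence
$$
{\sf Z}\,=\,y^{-j}\,{\sf B}^{\chi(\O_S)}\,{\sf C}^i\exp\sum_{a\ge3}f_a\kappa_a
$$
for universal elements $y,{\sf B},{\sf C},f_a$ of $\Q((x))((p))$. Twisting ${\mathcal L}$ by a line bundle from $B$ has the effect of translating $x$. Applying this to a constant family on an abelian surface gives $f_a=-\partial_x^{a-2}\log y$. Since $y/p=\frac x{1+x}(1+O(p))$, we may use $y/p$ in place of $x$ as a coordinate for taking residues.

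The two evaluations above hold for (\ref{res}) for all $j\in\Z$. Indeed, for an abelian surface and $j=0$ the residue is $\Res dx=0$. In the other missing cases we can choose the line bundle with $H^0=H^2=0$. Then $-{\mathcal W}$ is a vector bundle and the integrand is regular at $x=0$. We conclude that
$$
Dx\,=\,-D^2\log\vartheta\qquad\mbox{and}\qquad{\sf B}^2{\sf C}^iDx=\psi^i/(\phi\Delta),\qquad\mbox{so that}\qquad{\sf C}=\psi .
$$

Now let ${\mathcal L}$ be the normalized Poincar\'e bundle on a component $B$ of the Picard scheme of an abelian surface. The cohomological Fourier transform gives $\int_B\kappa_3^2=2j$ and $\int_B\kappa_4=1$. Thus
$$
\int_B{\sf Z}\,=\,\psi^iy^{-j}(jf_3^2+f_4)\,=\,\psi^i\,\partial_x(y^{-j}f_3).
$$
After integration by parts, its residue is the coefficient of $y^j$ in $d\psi^i/dx$. This is zero for $i=0$. For $i=1$ it remains to prove $D\psi=-\phi\,D^2\log\vartheta$.

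Let $v=\log\vartheta$, and let a prime denote $p\partial_p$. We have $-v''=\wp-E_2/12$, where $\wp=\frac1{12}+\frac p{(1-p)^2}+O(y)$, and the heat equation reads $Dv=\frac12(v''+v'^2)-\frac18E_2$. Using $12DE_2=E_2^2-E_4$, we find
$$
\frac{D\psi}\phi+D^2v\,=\,-\tfrac14v''''-\tfrac32v''^2+\tfrac14E_2v''-\tfrac18DE_2\,=\,\tfrac14\big(\wp''-6\wp^2+\tfrac1{24}E_4\big).
$$
This vanishes by the Weierstrass equation.
\end{proof}

In the next lemma only uniform thickenings contribute. This phenomenon was found for $K3$ surfaces in \cite{PT} and \cite{O}.

\begin{lemma}\label{interior}
In Lemma~\ref{univ} we have $\rho_0=\rho_1=0$, and on $\H^\circ$
$$
(-1)^n\,\Theta\,=\,-\sum_{r|(e,n)}\frac1r\sum_{j\ge0}\epsilon_i(j,n/r)\,\N_{e/r,j}.
$$
\end{lemma}

\begin{proof}
Take the constant family over $T=\H^\circ$. Let $w$ be the character of the coordinate $\xi$ on $\A^1$, so that ${\rm ch}(w)=e^{-z}$. The equivariant pushforward of $\cc$ to $T$ is $\cc|_{\xi=0}/(1-w)$. We can also compute it one vertex of the cube at a time, by virtual localization and Riemann-Roch \cite{FG}, \cite{Q}. Give $z$ degree one. The Chern character at each vertex starts in degree zero, since the relative virtual dimension is zero. Hence $\rho_0=0$. As in Lemma~\ref{cum}(b), the terms of degree zero give
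\begin{equation}\label{loc}
\Theta+\rho_1z\,=\,z\sum_{r}\frac{(-1)^{r-1}}r\sum_M\ \pi_{M*}\Big(\frac{[M]^{vir}}{e(N^{vir})}\Big).
\end{equation}
Here $\pi_M:M\to T$ runs over the components of the fixed loci in the $r$-fold products of the $\bP_{e_a,n_a}$. We only need the terms of codimension at most one on $T$.

A fixed point of one factor is a graded ideal. It is given by a strict chain $J_0\subset J_1\subset\dots\subset J_s=J$ on an abelian surface and by integers $0<r_1<\dots<r_s$, with $I=J_0+\sum\xi^{r_a}J_a$. Put $Q_a=J_a/J_{a-1}$. Then $I|_{\xi=0}$ has class $\bar I=J-\sum(1-w^{r_a})Q_a$, and by Lemma~\ref{derived}(b) the relative virtual tangent class is
\begin{equation}\label{tan}
\big(\RHom(J,J)-\RHom(\bar I,\bar I)\big)/(1-w).
\end{equation}
Its invariant part is $\sum_a\RHom(J_{a-1},Q_a)$.

The scheme of such chains has a second obstruction theory. Each component of the relative N\'eron-Severi scheme $\NS$ is either a component of $T$ or an immersed smooth divisor with normal bundle $\lambda^{-1}$. In the first case, give it the obstruction bundle $\lambda^{-1}$. Then $\NS$ has virtual tangent class $T_T-\lambda^{-1}$, and the virtual classes of its components push forward to the $\N_{e,j}$. The moduli space of rank one torsion-free sheaves $J'$ is smooth over $\NS$, with relative tangent class $\O+\lambda^{-1}-\RHom(J',J')$. On the product of these spaces ${\rm Ext}^2(J_{a-1},J_a)={\rm Hom}(J_a,J_{a-1})^*$ vanishes, by comparison of Hilbert polynomials. So each inclusion is parametrized by a zero scheme in a projective bundle, as above.

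The resulting virtual tangent class is again $T_T+\sum\RHom(J_{a-1},Q_a)$. The virtual class of a quasi-projective scheme depends only on the scheme and this $K$-theory class \cite[Theorem 4.6]{Si}. So we may use the second theory to compute $[M]^{vir}$. If $M$ has $s$ steps in all, counted over its factors, then $[M]^{vir}$ is obtained from $[\NS\times_T\dots\times_T\NS]^{vir}$, with $s$ factors, by smooth pullback and a localized Euler class. Its contribution therefore has codimension at least $s$ on $T$. This shows $\rho_1=0$. It also shows that only one factor with one step contributes to $\Theta$, and that the contribution is $[\NS]^{vir}$ times the integral over a fiber.

Consider such a step $J_0\subset J$ with exponent $r$. Let $Q_1$ have curve class $\delta$ of square $2j$, and Euler characteristic $m$. Then $e=r\,\omega\cdot\delta$ and $n=rm$. The class $V=\RHom(J_0,Q_1)$ has rank $v=m+2j$, and (\ref{tan}) equals
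$$
V(1+w+\dots+w^{r-1})-V^\vee(w^{-1}+\dots+w^{-r}).
$$
Thus $1/e(N^{vir})=(-1)^{(r-1)v}e(V^\vee w^{-r})$. The fiber has virtual tangent class $V+\O$ and virtual dimension $v+1$. The integral over it is
$$
\frac{(-1)^{(r-1)v}}{rz}\int c_{v+1}(V^\vee)\,=\,-\frac{(-1)^n}{rz}\,\epsilon_i(j,m).
$$
Substituting this in (\ref{loc}) gives the formula.
\end{proof}

\noindent{\bf Proof of the Main Theorem.}
Let ${\sf d}(X)$ be the logarithm of $Z_i$ minus the logarithm of the asserted product. We show that ${\sf d}(X)=0$ in three steps.

\medskip
{\em Step 1. There are formal series $\varepsilon(\alpha,\beta)$ in $p$ and $q$ such that, for every abelian fibration and every polarization,}
\begin{equation}\label{defect}
{\sf d}(X)\big|_{Q^\gamma=q^{\omega\cdot\gamma}}\,=\,\sum_x\varepsilon(\omega\cdot R_x,\,\omega\cdot E_x).
\end{equation}
Fix a monomial $p^nq^e$ and finitely many fibrations polarized of type $(1,t)$. By Lemmas~\ref{cum}, \ref{univ} and \ref{interior}, the coefficient in $\log Z_i$ is $(-1)^n\deg f^*\Theta$. The formula of Lemma~\ref{interior} holds on $\H$ up to a combination of components of $\partial$. By Lemmas~\ref{closure} and \ref{euler}, the degree of its right side is the coefficient in the logarithm of those factors of the asserted product that are not indexed by $x$. The remaining factors depend only on the types of the scrolls.

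By Lemma~\ref{H}(c), the coefficient of ${\sf d}(X)$ is therefore a linear function of the numbers of scrolls of each type, on the chosen finite set. Since this holds for every finite set, one linear function works for all fibrations.

\medskip
{\em Step 2. ${\sf d}(X_1)=0$.} Let $Q_1$ and $Q_2$ correspond to the fiber $F$ of $S$ and to $E$. The ordinary DT invariant of $X_1$ in class $hF+dE$ vanishes if $h>0$, by deforming $S$. It vanishes if $n\ne0$, by the action of $E$. The remaining Hilbert schemes are the $S^{[d]}$. So $Z_0=\prod(1-Q_2^d)^{-24}$, as required.

By Lemma~\ref{CY}, the Igusa cusp form formula of \cite{OP1} and \cite{OS}, in the form stated in \cite[Section 0.5]{BO}, says
$$
Z_1\,=\,(1-p)^{-2}\prod_{h,d,m}(1-p^mQ_1^hQ_2^d)^{-24(\wp\phi)(hd,m)}.
$$
A class in $H_2(F\times E)$ over $hF+dE$ has a further component in $H_1(F)\otimes H_1(E)$. If that component is zero, the class is Hodge everywhere and contributes $-2$ to (\ref{NL}). Otherwise the class is Hodge where the component is an isogeny, of degree $k=hd-j>0$. Its period has no zero at a singular fiber, by (\ref{per}) with $\ell=s=0$.

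The map from the base to the stack of elliptic curves has degree $48$. The integer matrices of determinant $k$ form $\sigma_1(k)$ free orbits under $SL_2(\Z)$. Therefore
$$
\sum_jNL_{hF+dE,\,j}\;y^{hd-j}\,=\,-2+48\sum_{k>0}\sigma_1(k)y^k\,=\,-2E_2 .
$$
Since $-2E_2\phi-24\psi=-24\wp\phi$, the two products agree.

\medskip
{\em Step 3. $\varepsilon(\alpha,\beta)=0$.} We use induction on $N=\gcd(\alpha,\beta)$. For $N=1$, apply (\ref{defect}) and Step 2 to $X_1$ with the polarization $\alpha\omega_1+\beta\omega_2$.

Let $N>1$. First polarize $X_N$ by $a\omega_1+b\omega_2$, where $a$ and $b$ are distinct primes greater than $N$. By (\ref{types}), each scroll has $\gcd(a\nu,bn)=\gcd(\nu,n)<N$. So ${\sf d}(X_N)$ vanishes under all these specializations. For $a,b>\max(h,d)$, the number $ah+bd$ determines the pair of nonnegative integers $(h,d)$. Hence ${\sf d}(X_N)$ vanishes as a series in the two degrees $\omega_1\cdot\gamma$ and $\omega_2\cdot\gamma$. It therefore vanishes for {\em every} polarization $a\omega_1+b\omega_2$.

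Now write $N=\nu_0n_0$, where $\nu_0$ is the largest divisor of $N$ prime to $\alpha/N$. Put $a=\alpha/\nu_0$ and $b=\beta/n_0$. Then $a$ is prime to $\nu_0$, $b$ is prime to $n_0$, and $\gcd(a,b)=\gcd(\nu_0,n_0)=1$. For any factorization $N=\nu n$, it follows that $\gcd(a\nu,bn)$ divides $\gcd(\nu,\nu_0)\gcd(n,n_0)$. This is less than $N$ unless $(\nu,n)=(\nu_0,n_0)$. So for this polarization the right side of (\ref{defect}) is a positive multiple of $\varepsilon(\alpha,\beta)$, while the left side is zero. This completes the induction.

\medskip
Thus ${\sf d}(X)$ vanishes under the specialization given by any ample class. A suitable ample class separates a given effective curve class from all others, so ${\sf d}(X)=0$. \qed

\section{Modularity}

Let $X$ be Calabi-Yau, so that $\deg\lambda=2$, and fix a polarization of type $(1,t)$. For $e\in\Z/2t$ put
$$
\N_e=\sum_{j\in\Z}NL_{e,j}\,y^{e^2/4t-j},\qquad
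\theta^{\alpha,\beta}_e=\sum_{h,d\in\Z,\ \alpha h+\beta d=e}y^{(\alpha h-\beta d)^2/4t}.
$$
Let $\theta$ be the sum of the $\theta^{\alpha,\beta}$ over the singular fibers. Write $M_k$ for the space of holomorphic modular forms of weight $k$ for the Weil representation of the lattice $\langle2t\rangle$. By (\ref{per}), $\theta^{\alpha,\beta}$ is the theta series attached to the isotropic plane $\langle u_{13},u_{14}\rangle$ in $\omega^\perp$, and it lies in $M_{1/2}$.

Bruinier and Zemel \cite{BZ} proved that the generating series of special divisors on a toroidal compactification of an orthogonal Shimura variety is modular, after adding explicit multiples of the boundary divisors. For the Shimura threefold of $\omega^\perp$, the multiplicity along the divisor of an isotropic plane, in the term with exponent $a$, is $2a$ times the corresponding coefficient of the theta series of that plane. Our curve meets only boundary divisors of this kind, and $\zeta$ is their local equation. By Lemma~\ref{closure} their theorem gives
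\begin{equation}\label{BZ}
\N+2D\theta\ \in\ M_{5/2}.
\end{equation}
For $f\in M_{1/2}$, the form $f^\sharp=E_2f-24Df$ lies in $M_{5/2}$. So $\N+\frac1{12}E_2\theta\in M_{5/2}$ as well.

\bigskip
\noindent{\bf Proof of Theorem~\ref{mod}.}
The series
$$
F\,=\,\N\phi-\theta\psi\,=\,\big(\N+\tfrac1{12}E_2\theta\big)\phi-\theta\,\wp\phi
$$
is a vector-valued weak Jacobi form of weight $1/2$ and index one, with integer coefficients. By the Main Theorem, $Z_1$ specializes to $\prod(1-p^mq^e)^{a(e,m)}$, where $a(e,m)$ is the coefficient of $y^{e^2/4t}p^m$ in $F_e$. The product is over $e>0$, and over $m>0$ when $e=0$.

The theta decomposition of $F$ is a weakly holomorphic form of weight zero for $\langle2t\rangle\oplus\langle-2\rangle$. By \cite[Theorem 13.3]{B1}, the product is, up to a monomial, the expansion of a meromorphic automorphic form of weight $a(0,0)/2$. Since $a(0,0)=4-s_X$, this proves (a).

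By the GW/PT correspondence \cite{P} and the DT/PT correspondence \cite{Br}, we have $\sum_gGW_g\,u^{2g-2}=DT_1/DT_0$ at $p=e^{iu}$. Expand $F=\sum_{g\geq0}(iu)^{2g}F_g$. For a vector-valued series $f$, let $f(e)$ be the coefficient of $y^{e^2/4t}$ in $f_e$. For $g\geq1$ put
$$
{\mathcal S}_g(f)\,=\,-\frac{B_{2g}}{4g}f(0)+\sum_{k,e>0}k^{2g-1}f(e)\,q^{ke},
$$
where $B_{2g}$ is the Bernoulli number. At $p=1$ we have $\phi=0$ and $\psi=1$. So (\ref{DT}) and the Main Theorem give the formula for $GW_0$. Expanding the logarithm of the product gives
\begin{equation}\label{GW}
\sum_{g\ge0}\frac{GW_g}{GW_0}\,u^{2g}\,=\,\exp\Big(-\sum_{g\ge1}(-u^2)^g\,{\mathcal S}_g(F_g)\Big).
\end{equation}
The constant terms here come from the factor $-p/(1-p)^2$.

For $f\in M_{2g+1/2}$ and $g\ge1$, the series ${\mathcal S}_g(f)$ is a modular form of weight $4g$ for $\Gamma_0(t)$. This is the Shimura lift, which is \cite[Theorem 14.3]{B1} for the lattice $U\oplus\langle2t\rangle$. Now $F_g$ is quasi-modular of weight $2g+\frac12$ and depth at most $g$, and its coefficient of $E_2^g$ is a multiple of $\theta$. So it is a linear combination of $D^g\theta$ and of series $D^af$ with $a<g$ and $f\in M_{2g-2a+1/2}$. From the definition,
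\begin{align*}
{\mathcal S}_g(D^af)&=(4t)^{-a}(q\partial_q)^{2a}{\mathcal S}_{g-a}(f),\\
{\mathcal S}_g(D^g\theta^{\alpha,\beta})&=-\tfrac1{24}(4t)^{-g}(q\partial_q)^{2g-1}\big(\alpha E_2(q^\alpha)+\beta E_2(q^\beta)\big).
\end{align*}
Both are quasi-modular of weight $4g$ for $\Gamma_0(t)$. So (b) follows from (\ref{GW}). \qed

\bigskip
\noindent{\bf Proof of Corollary~\ref{V8}.}
We recall the following facts from \cite{GP} and \cite{GPa}. The threefold $V_8$ is a small resolution of an intersection of four quadrics in $\PP^7$ with $64$ nodes. The hyperplane class is a polarization of type $(1,8)$ and embeds the fibers. The sections are the $64$ exceptional curves, which have degree zero. There are eight singular fibers, each a translation scroll of an elliptic normal curve, and hence of type $(1,8)$. So Theorem~\ref{mod}(b) applies, and it remains to find $\N$.

For $t=8$, the Riemann-Roch formula in \cite{B2} gives
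$$
\dim M_{5/2}=9+\tfrac{15}8-\tfrac52-3-\tfrac{19}8=3 .
$$
Define $h(k)$ by $\sum h(k)y^{k/4}=(E_2-24D)\sum_{k\in\Z}y^{k^2/4}$, and put
$$
{\mathcal G}_e\,=\,\sum_j\ \sum_{a|(e,j,8)}a^2\,h\Big(\frac{e^2-32j}{a^2}\Big)\,y^{e^2/32-j}.
$$
This is the image of $(\theta^{1,1})^\sharp$ under the Hecke operator that raises the index of skew-holomorphic Jacobi forms from $1$ to $8$ (cf. \cite{Sk}). So it lies in $M_{5/2}$. The coefficients at $(e,j)=(0,0),(8,2),(1,0)$ of ${\mathcal G}$, $(\theta^{1,8})^\sharp$ and $(\theta^{2,4})^\sharp$ are
$$
(85,5,-10),\qquad(1,0,\tfrac14),\qquad(1,1,0).
$$
These vectors are independent, so the three forms are a basis.

By the Hodge index theorem and (\ref{per}), $NL_{0,0}=-2$ and $NL_{8,2}=0$. Also $NL_{1,0}=0$. Indeed, a contribution would come from an elliptic curve of degree one, or from a scroll with $s=0$, whose rulings would be nodal curves of degree one. Thus the form (\ref{BZ}) has coefficients $(-2,0,\frac12)$, and
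\begin{equation}\label{N8}
\N\,=\,-\tfrac1{30}\,{\mathcal G}+\tfrac23(\theta^{1,8})^\sharp+\tfrac16(\theta^{2,4})^\sharp-16\,D\theta^{1,8},\qquad\theta=8\,\theta^{1,8}.
\end{equation}
Together with (\ref{GW}), this determines every $GW_g$. \qed

\begin{rem}
In genus one, $F_1=\N$. For $V_8$, the formula (\ref{N8}) gives $GW_1/GW_0=\frac1{12}+14q^4+16q^5+\cdots$. A form of weight four for $\Gamma_0(8)$ is determined by its first five coefficients, so
$$
\frac{GW_1}{GW_0}\,=\,\frac{E_4(q)+3E_4(q^2)+12E_4(q^4)+64E_4(q^8)}{960}+\frac{\eta(q^2)^4\eta(q^4)^4}4+\frac{q\partial_qE_2(q)}{48}.
$$
\end{rem}

\end{document}
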